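\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ad}{Ad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title{Optimal decay of matrix coefficients for simple groups of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple group of rank at least two over a local field of characteristic zero, not of absolute type $G_2$. We compute the optimal $L^p$ exponent for the matrix coefficients of its unitary representations. We also bound these coefficients by one explicit spherical function, which is best possible except perhaps for the rank four forms of $E_7$ and $E_8$.
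\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a local field of characteristic zero, archimedean or not. Let $G$ be the group of $k$-points of a simply connected, absolutely almost simple group of $k$-rank $r\ge2$, and let $K$ be a special maximal compact subgroup. Let $p(G)$ be the infimum of the numbers $p\ge2$ such that the $K$-finite matrix coefficients of every nontrivial irreducible unitary representation of $G$ belong to $L^p(G)$. The finiteness of $p(G)$ is a quantitative form of property (T). The following problem goes back to Cowling and Howe.

\begin{problem}\cite{Cow79,How82}\label{problem}
Determine $p(G)$, and find the best uniform pointwise bound for these matrix coefficients.
\end{problem}

The value of $p(G)$ is known for $\SL_n$ and $\Sp_{2n}$, cf.~\cite{Cow79,How82,Oh02}. Li \cite{Li95} found it for most archimedean classical groups. Li and Zhu \cite{LZ96} obtained estimates for archimedean exceptional groups, and Loke and Savin \cite{LS06} treated split simply laced groups. The best bound that applies to all $G$ is due to Oh \cite{Oh02}. It is usually not sharp: for split $F_4$ it gives $p(G)\le11$. For groups of absolute type $G_2$ the whole unitary dual is known \cite{Duf79,Vog94,Mui97}, and \emph{we exclude these groups throughout}.

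Our first theorem gives $p(G)$ in all the other cases.

\begin{theorem}[Theorem~\ref{thm-p}]\label{main-p}
The number $p(G)$ is given by the following table, in which $n=\dim V$ whenever a space $V$ occurs.
\begin{center}
\begin{tabular}{l|l}
$G$ & $p(G)$\\ \hline
$\SL_n(D)$, $D$ a central division algebra & $2n-2$\\
$\Sp_{2r}$ & $2r$ if $k\ne\C$, \ $4r$ if $k=\C$\\
$\Spin(V)$, $V$ quadratic, $n\ge7$ & $n-2$, except $6$ for $\Spin_7(\C)$\\
$\SU(V)$, $V$ hermitian & $2n-2$\\
$\Sp(V)$, $V$ quaternionic hermitian & $2n-1$\\
$\Spin(V)$, $V$ quaternionic skew-hermitian, $n\ge5$ & $2n-3$\\
triality $D_4$ & $6$\\
$F_4$ & $11/2$ if $k\neq\C$, \ $22/3$ if $k=\C$\\
$E_6$ of rank $6$ or $4$ & $8$\\
$E_{6(-14)}$, \ $E_{6(-26)}$, \ $p$-adic $E_6$ of rank $2$ & $22/3$, \ $4$, \ $7$\\
$E_7$ of rank $7$, \ $4$, \ $3$ & $9$, \ $26/3$, \ $17/2$\\
$E_8$ of rank $8$ or $4$ & $29/3$
\end{tabular}
\end{center}
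\end{theorem}

The table includes the known values mentioned above. To our knowledge the exact value is new for $F_4$, for triality $D_4$, for the non-split forms of $E_6,E_7,E_8$ other than $E_{6(-26)}$, and in general for the $p$-adic unitary, quaternionic, odd orthogonal and non-split orthogonal groups.

Theorem~\ref{main-p} comes from a pointwise statement. Let $\rho$ be the half sum of the positive restricted roots. For a real dominant $\nu$, let $\varphi_\nu$ be the spherical function with parameter $\nu$, so that $\varphi_\rho=1$ and $\varphi_0$ is the function $\Xi$ of Harish-Chandra. In Section~\ref{ss-list} we write down a dominant linear form $\lambda_G$ and put $\nu_G=\rho-\lambda_G$.

\begin{theorem}[Theorems~\ref{thm-upper} and \ref{thm-lower}]\label{main-pointwise}\leavevmode
\begin{itemize}
\item[(1)] Let $\pi$ be a unitary representation of $G$ without nonzero invariant vectors. Then $\langle\pi(g)v,v'\rangle=O(\varphi_{\nu_G}(g))$ for all smooth vectors $v,v'$. For $K$-fixed unit vectors the implied constant is $1$.
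\item[(2)] Suppose that $G$ is not a rank four form of $E_7$ or $E_8$. If (1) holds with a dominant $\nu$ in place of $\nu_G$, then $\nu\ge\nu_G$ on the positive Weyl chamber.
\end{itemize}
\end{theorem}

By the theory of asymptotic expansions, it is enough to estimate matrix coefficients along the edges of the Weyl chamber. With at most one exception, each edge is orthogonal to a long root $\beta$. The root group $U_\beta$ is the center of a Heisenberg group, and the Weil representation forces decay along that edge. This use of the Weil representation is due to Howe, and it also underlies \cite{Li95,LZ96,LS06}. It controls the vectors whose $U_\beta$-spectrum stays away from zero. If one passes to all vectors by restricting to the centralizer of $U_\beta$, some of the decay can be lost.

The main point of this paper is a way to avoid the loss. The part of a vector with small $U_\beta$-spectrum is an average of translates by large elements of $U_\beta$, and these translates move the Cartan projection off the edge. On the edge where the decay is slowest, moving off the edge is a gain. This yields a maximum principle, Proposition~\ref{prop-max}. The remaining edge is handled by commuting subgroups of rank one, in the manner of \cite{How82,Oh02}. The lower bounds come from Weil representations and from the known minimal representations.

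For the rank four forms of $E_7$ and $E_8$ we prove the optimality of $\nu_G$ only on two of the four edges. This determines $p(G)$, but we do not claim that the pointwise bound is optimal for these groups.

Section~\ref{s-prelim} collects background and defines $\lambda_G$. Sections~\ref{s-wall} and \ref{s-edge} contain the estimates along the two kinds of edges. The upper bound is proved in Section~\ref{s-upper} and the lower bound in Section~\ref{s-lower}. The computations with roots are in Appendix~\ref{appendix}.

\section{Preliminaries}\label{s-prelim}

Let $|\cdot|$ be the module of $k$, which is the square of the usual absolute value if $k=\C$. On each finite-dimensional $k$-vector space we fix a continuous function $\|\cdot\|$, positive away from $0$, with $\|tX\|=|t|\,\|X\|$.

Let $A$ be a maximal split torus of $G$ and put $\fa=X_*(A)\otimes\R$. Let $\Phi$ be the restricted root system, $m_\alpha=\dim_k\g_\alpha$, and $2\rho=\sum_{\alpha>0}m_\alpha\alpha$. A root is \emph{long} if it has maximal length. The Cartan projection $\mu:G\to\fa^+$ is normalized by $\mu(y(t))=(\log|t|)y$ for a dominant cocharacter $y$ and $|t|\ge1$. We write $y_1,\dots,y_r$ for rational generators of the edges of $\fa^+$. All our statements are homogeneous in $y$, so we freely replace a rational $y$ by a multiple that is a cocharacter.

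\subsection{Spherical functions and matrix coefficients}

In this subsection $G$ may also be a semisimple group of rank one or a finite central extension of one, until Theorem~\ref{thm-asymp}. For dominant $\nu\in\fa^*$ we have the standard estimate
\begin{equation}\label{eq-sph}
e^{(\nu-\rho)(\mu(g))}\ll\varphi_\nu(g)\ll_\epsilon e^{(\nu-\rho+\epsilon\rho)(\mu(g))}\qquad(\epsilon>0).
\end{equation}
Call $\nu$ \emph{symmetric} if it is fixed by the opposition involution. In that case $\varphi_\nu(g^{-1})=\varphi_\nu(g)$.

Let $\nu$ be dominant and symmetric. We call a unitary representation $\pi$ \emph{$\nu$-bounded} if
\[
\|\pi(f)\|\le\int\varphi_\nu\,dF
\]
whenever $f$ is a complex measure, $F$ is a compactly supported bi-$K$-invariant measure, and $|f|\le F$. This property passes to direct integrals. The $0$-bounded representations are the tempered ones. Integration against $\varphi_\nu$ is multiplicative on bi-$K$-invariant measures, so for a $\nu$-bounded $\pi$ and two such pairs $(f,F)$, $(f',F')$ we have
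\begin{equation}\label{eq-sandwich}
\|\pi(f')\pi(g)\pi(f)\|\le\varphi_\nu(g)\int\varphi_\nu\,dF\int\varphi_\nu\,dF'.
\end{equation}
The next lemma is the argument of \cite{CHH88}, in the form used in \cite{Cow23}.

\begin{lemma}\label{lem-chh}
Suppose that $\langle\pi(g)v,v\rangle=O(\varphi_{\nu+\epsilon\rho}(g))$ for all $\epsilon>0$ and all $v$ in a set spanning a dense subspace. Then $\pi$ is $\nu$-bounded.
\end{lemma}

\begin{proof}
By the spectral theorem, $\|\pi(f)\|$ is the supremum over these $v$ of
\[
\lim_{n\to\infty}\langle\pi(f^**f)^nv,v\rangle^{1/2n}.
\]
The inner product is at most a constant, independent of $n$, times $(\int\varphi_{\nu+\epsilon\rho}\,dF)^{2n}$. Let $n\to\infty$ and then $\epsilon\to0$.
\end{proof}

Let $S$ be a closed algebraic subgroup. If $k$ is archimedean, a parametrix for a high power of an elliptic operator on $S$ gives finitely many $f_i\in C_c(S)$, and elements $D_i$ of the enveloping algebra of $S$, such that
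\begin{equation}\label{eq-factor}
v=\sum_i\pi(f_i)\pi(D_i)v
\end{equation}
for every smooth vector $v$ of every unitary representation. If $k$ is $p$-adic, then $v=\pi(f)v$, where $f$ is the normalized characteristic function of a compact open subgroup of $S$ fixing $v$. We refer to this identity also as \eqref{eq-factor}.

\begin{lemma}\label{lem-product}
Let $S_1,\dots,S_n$ be commuting semisimple subgroups of $G$, and suppose that $\pi|_{S_j}$ is $\nu_j$-bounded. Then for smooth $v,v'$ and $g_j\in S_j$,
\[
\langle\pi(g_1\cdots g_n)v,v'\rangle\ll\prod_j\varphi^{S_j}_{\nu_j}(g_j).
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq-factor} to $v$ and $v'$ for each $S_j$ in turn. Operators coming from different $S_j$ commute, so \eqref{eq-sandwich} applies to each group separately.
\end{proof}

Now let $\pi$ be a nontrivial irreducible unitary representation of our group $G$. Let $d_\pi(y)$ be the supremum of the numbers $d$ such that all $K$-finite coefficients of $\pi$ are $O(|t|^{-d})$ at $y(t)$ as $|t|\to\infty$. It may be infinite.

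\begin{theorem}\label{thm-asymp}\leavevmode
\begin{itemize}
\item[(1)] We have $d_\pi(y_i)>0$ for all $i$.
\item[(2)] If $\lambda\in\fa^*$ and $\lambda(y_i)<d_\pi(y_i)$ for all $i$, then all $K$-finite coefficients of $\pi$ are $O(e^{-\lambda(\mu(g))})$.
\item[(3)] If all $K$-finite coefficients of $\pi$ lie in $L^p(G)$, then $d_\pi(y_i)\ge2\rho(y_i)/p$ for all $i$.
\end{itemize}
\end{theorem}

Part (1) is contained in \cite{Oh02}. Parts (2) and (3) are the usual consequences of the asymptotic expansions of matrix coefficients along the walls; see \cite{CM82} for archimedean $k$ and \cite[\S4]{Cas95} for $p$-adic $k$.

\subsection{The list of groups}\label{ss-list}

By the classification \cite{Tit66}, $G$ belongs to one of the six cases below. Spin groups of quadratic spaces of dimension $5$ and $6$ appear in (A) or (C). The skew-hermitian group with $n=4$ appears in (B), by triality. We call $G$ \emph{odd} if $k\ne\C$ and $G$ is $\Sp_{2r}$, the spin group of an odd-dimensional quadratic space, or split $F_4$.

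\begin{itemize}
\item[(A)] $\Phi=A_{n-1}$ with multiplicity $m$, so $G=\SL_n(D)$ or $E_{6(-26)}$. The $y_j$ are the fundamental coweights, and $\lambda_G(y_j)=\frac m2\min(j,n-j)$.

\item[(B)] $G=\Spin(V)$ with $V$ quadratic of dimension $n\ge7$. Put $M=(n-3)/2$ if $G$ is odd, and $M=(n-4)/2$ otherwise. In the usual coordinates $e_1,\dots,e_r$ put $y_j=(1^j,0^{r-j})$ and $\lambda_G(y_j)=\min(j,M)$. If $n=2r$, the last two edges are spanned instead by $(1^{r-1},\pm1)$. An outer automorphism exchanges them and fixes $\lambda_G$, so it suffices to consider $y_r$.

\item[(C)] $\Phi=C_r$ or $BC_r$, and the roots $e_i\pm e_j$, $e_i$, $2e_i$ have the following multiplicities $(a,b,c)$.
\begin{center}
\begin{tabular}{ll|ll}
symplectic&$(1,0,1)$&quaternionic skew-hermitian&$(4,4n-8r,1)$\\
hermitian&$(2,2n-4r,1)$&$E_{6(-14)}$, $r=2$&$(6,8,1)$\\
quaternionic hermitian&$(4,4n-8r,3)$&$E_{7(-25)}$, $r=3$&$(8,0,1)$
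\end{tabular}
\end{center}
In the skew-hermitian case $n\ge5$. Put $\kappa=1$ if $G$ is odd, and $\kappa=a/2$ otherwise. Put $y_j=(1^j,0^{r-j})$ and
\[
\lambda_G=\kappa(e_1+\dots+e_{r-1})+\min(\kappa,\tfrac b2+c)\,e_r.
\]

\item[(E)] $G$ is split of type $E_6$, $E_7$ or $E_8$, and $\lambda_G$ is the fundamental weight of the branch node.

\item[(F)] $\Phi=F_4$, the long roots have multiplicity $1$, and the short roots have multiplicity $m=1,2,4,8$. The absolute type is $F_4,E_6,E_7,E_8$ respectively. On the fundamental coweights in Bourbaki's order, $\lambda_G$ has the values
\begin{center}
\begin{tabular}{c|c|c|c}
$k=\C$& $m\le2$, $k\ne\C$&$m=4$&$m=8$\\ \hline
$(\frac52,\frac92,6,3)$&$(3,6,8,4)$&$(4,8,12,6)$&$(6,12,18,10)$.
\end{tabular}
\end{center}

\item[(G)] $\Phi=G_2$, the long roots have multiplicity $1$, and the short roots have multiplicity $m=3$ (triality $D_4$) or $m=9$ (an inner form of $E_6$). Here $k$ is $p$-adic. Let $y_1$ and $y_2$ be the coroots of the dominant short root and the dominant long root. Put $\lambda_G(y_1)=(m+3)/2$ and $\lambda_G(y_2)=(m+5)/4$.
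\end{itemize}

By inspection, $\lambda_G$ and $\nu_G=\rho-\lambda_G$ are both dominant and symmetric, and $\lambda_G(y_i)>0$ for all $i$. We call the following edges \emph{special}: $y_1$ in case (B) with $r=2$, $y_r$ in case (C), and $y_2$ in case (G).

\subsection{Weil representations}\label{ss-weil}

Let $\beta$ be a long root, and let $\g_1$ be the sum of the $\g_\alpha$ with $\langle\alpha,\beta^\vee\rangle=1$. Then $H=\exp(\g_1\oplus\g_\beta)$ is two-step nilpotent with center $U_\beta$. Every nonzero element of $\g_{-\beta}$ lies in an $\mathfrak{sl}_2$-triple with neutral element $\beta^\vee$. Hence for every nonzero $\xi\in\g_\beta^*$ the form $\xi([\cdot,\cdot])$ on $\g_1$ is nondegenerate. The centralizer $J$ of $U_\beta$ and $U_{-\beta}$ preserves these forms.

Let $\pi$ be a unitary representation of $G$ without invariant vectors. By the Howe--Moore theorem \cite{HM79}, no noncompact closed subgroup fixes a nonzero vector. The Stone--von Neumann theorem therefore gives
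\begin{equation}\label{eq-svn}
\pi|_{JH}=\int^\oplus_{\g_\beta^*\smallsetminus0}\Omega_\xi\otimes\sigma_\xi .
\end{equation}
Here $\Omega_\xi$ is the Heisenberg--Weil representation and $\sigma_\xi$ is trivial on $H$. In general both are projective representations of $J$.

For a cocharacter $y$ with $\beta(y)=0$, put
\[
\omega_\beta(y)=\frac14\sum_{\langle\alpha,\beta^\vee\rangle=1}m_\alpha|\alpha(y)|.
\]
Let $X^+$ and $X^-$ be the sums of the positive and of the negative weight spaces of $y$ in $\g_1$. They are abelian subalgebras, in duality under $\xi([\cdot,\cdot])$, and $\Ad y(t)$ has module $|t|^{\pm2\omega_\beta(y)}$ on $X^\pm$. The Schr\"odinger model realizes $\Omega_\xi$ on vector-valued functions on $X^-$. There $X^-$ acts by translations, $X^+$ acts by multiplication by characters, and up to a scalar of modulus one
\begin{equation}\label{eq-weil}
\langle\Omega_\xi(y(t))f,f'\rangle=|t|^{-\omega_\beta(y)}\int_{X^-}\langle f(x),f'(\Ad y(t)x)\rangle\,dx .
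\end{equation}

Suppose that $G$ is odd. We attach to $\beta$ long roots $\gamma_j$, orthogonal to $\beta$ and to each other:
\begin{itemize}
\item for $\Sp_{2r}$ and $\beta=2e_i$, the roots $2e_j$ with $j\ne i$;
\item for $\Spin(V)$ and $\beta=e_i\pm e_j$, the root $e_i\mp e_j$;
\item for $F_4$, the three positive long roots orthogonal to $\beta$.
\end{itemize}
The group $L_j\cong\SL_2(k)$ of $\gamma_j$ acts on $\g_1$ by trivial representations and by $1$, $n-4$ or $5$ copies of the standard representation respectively. This number is odd, so the metaplectic cover does not split over $L_j$. Thus $\sigma_\xi|_{L_j}$ is a genuine representation of $\Mp_2(k)$. An irreducible genuine unitary representation of $\Mp_2(k)$ is tempered, or a complementary series with exponent less than $1/2$, or an even Weil representation, cf.~\cite{Gel76}. By Lemma~\ref{lem-chh},
\begin{equation}\label{eq-genuine}
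\sigma_\xi|_{L_j}\text{ is }\tfrac12\rho_{L_j}\text{-bounded}.
\end{equation}
Accordingly we put
\[
w_\beta(y)=\omega_\beta(y)+\frac14\sum_j|\gamma_j(y)|\quad\text{if $G$ is odd},\qquad w_\beta(y)=\omega_\beta(y)\quad\text{otherwise}.
\]
The following lemma is verified in Appendix~\ref{appendix}.

\begin{lemma}\label{lem-roots}\leavevmode
\begin{itemize}
\item[(1)] For every non-special edge $y_i$ there is a long root $\beta$ with $\beta(y_i)=0$ and $w_\beta(y_i)\ge\lambda_G(y_i)$.
\item[(2)] The number $\max_i2\rho(y_i)/\lambda_G(y_i)$ is the one listed in Theorem~\ref{main-p}.
\end{itemize}
\end{lemma}

\section{The non-special edges: a maximum principle}\label{s-wall}

In this section $\beta$ is a positive long root and $y$ is a dominant cocharacter with $\beta(y)=0$. Fix a Schwartz--Bruhat function $\chi$ on $\g_\beta$ whose Fourier transform has compact support and equals $1$ near $0$. For $T\in k$ with $|T|\ge1$, put
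\[
E_T=\int_{\g_\beta}\chi(X)\pi(\exp TX)\,dX.
\]
In \eqref{eq-svn} this operator is multiplication by $\widehat\chi(T\xi)$. So $1-E_T$ is uniformly bounded and is supported where $\|\xi\|\gg|T|^{-1}$.

\subsection{The high frequencies}

\begin{proposition}\label{prop-high}
There is a constant $C$, depending only on $G$, with the following property. If $\pi$ has no invariant vectors and $v,v'$ are smooth, then for every $\epsilon>0$ and all $|t|,|T|\ge1$,
\[
\langle\pi(y(t))(1-E_T)v,v'\rangle\ll_{v,v',\epsilon}|T|^C|t|^{-w_\beta(y)+\epsilon}.
\]
\end{proposition}

\begin{proof}
Let $f^\pm\in C_c(X^\pm)$. In the Schr\"odinger model $\Omega_\xi(f^-)$ is convolution by $f^-$, and $\Omega_\xi(f^+)$ is multiplication by the Fourier transform of $f^+$ for the pairing $\xi([\cdot,\cdot])$. The Hilbert--Schmidt norm of their product on scalar functions gives
\[
\|\Omega_\xi(f^-)\Omega_\xi(f^+)\|\ll\|\xi\|^{-\frac12\dim X^+}\|f^-\|_2\|f^+\|_2 .
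\]
Conjugation by $y(t)$ replaces $f^+$ by a dilate with the same $L^1$ norm, whose $L^2$ norm is $|t|^{-\omega_\beta(y)}\|f^+\|_2$. Hence for $\|\xi\|\gg|T|^{-1}$,
\begin{equation}\label{eq-hs}
\|\Omega_\xi(f^-)\Omega_\xi(y(t))\Omega_\xi(f^+)\|\ll|T|^{\frac12\dim X^+}|t|^{-\omega_\beta(y)}.
\end{equation}
Apply \eqref{eq-factor} to $v$ with the group $X^+$, and to $v'$ with the group $X^-$. Our coefficient becomes a finite sum of terms
\begin{equation}\label{eq-terms}
\langle\pi(f^-)\pi(y(t))\pi(f^+)(1-E_T)u,u'\rangle
\end{equation}
with $u,u'$ smooth. If $G$ is not odd, \eqref{eq-hs} finishes the proof.

Suppose that $G$ is odd, so that $m_\beta=1$ and $\xi$ is a scalar. We claim that on the set $\|\xi\|\gg|T|^{-1}$ the components $u_\xi$ are smooth for $\sigma_\xi|_{\prod L_j}$, with a loss polynomial in $|T|$.

If $k=\R$, an element $Y$ of the Lie algebra of $L_j$ acts in $\Omega_\xi$ as $\xi^{-1}Q_Y$, where $Q_Y$ is a quadratic element of the enveloping algebra of $H$ that does not depend on $\xi$. So $\sigma_\xi(Y)=\pi(Y)-\xi^{-1}\pi(Q_Y)$. The $\sigma$-derivatives of order $N$ of $(1-E_T)u$ therefore have norm $O(|T|^N)$.

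If $k$ is $p$-adic, then $u$ is fixed by $\exp\Lambda$ for a lattice $\Lambda\subset\g_1$, and $u_\xi=0$ for large $\xi$. The dual lattice of $\Lambda$ for $\xi([\cdot,\cdot])$ is contained in a fixed multiple of $T\Lambda$. The lattice model shows that the principal congruence subgroup of $L_j$ modulo a fixed multiple of $T^{-1}$ acts trivially on the $\Lambda$-fixed vectors of $\Omega_\xi$. After shrinking it by a bounded amount we may assume that it fixes $u$. It then fixes $u_\xi$ through $\sigma_\xi$, and its volume is $\gg|T|^{-3}$.

This proves the claim, and the same holds for $u'$. We may thus apply \eqref{eq-factor} once more, to $u_\xi$ and $u'_\xi$ with the representations $\sigma_\xi|_{L_j}$, at the cost of a fixed power of $|T|$. Write
\[
y=y'+\sum_j\tfrac12\gamma_j(y)\gamma_j^\vee .
\]
Then $y'(t)$ centralizes each $L_j$. Since $\Mp_2(k)$ is perfect, $\sigma_\xi(y'(t))$ and the groups $\sigma_\xi(L_j)$ commute with each other. In each fiber, the operator to be estimated is now the tensor product of the operator in \eqref{eq-hs} with
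\[
\sigma_\xi(y'(t))\prod_j\sigma_\xi(h_j')\,\sigma_\xi\big(\gamma_j^\vee(t^{\gamma_j(y)/2})\big)\,\sigma_\xi(h_j),
\]
where $h_j,h_j'$ are the functions supplied by \eqref{eq-factor}. By \eqref{eq-genuine} and \eqref{eq-sandwich}, the norm of this operator is at most a fixed power of $|T|$ times $O(|t|^{-\frac14\sum|\gamma_j(y)|+\epsilon})$. Integrating over $\xi$ and using the Cauchy--Schwarz inequality gives the required bound for \eqref{eq-terms}.
\end{proof}

\subsection{The low frequencies}

\begin{proposition}\label{prop-max}
Let $\pi$ be nontrivial and irreducible. Let $\lambda\in\fa^*$ be regular and dominant, and suppose that $d_\pi(y_i)\ge\lambda(y_i)$ for all $i$. If $w_\beta(y)>\lambda(y)$, then $d_\pi(y)>\lambda(y)$.
\end{proposition}

\begin{proof}
Let $v,v'$ be $K$-finite and let $\frac12<\theta<1$. By Theorem~\ref{thm-asymp}(2),
\[
\langle\pi(g)v,v'\rangle\ll e^{-\theta\lambda(\mu(g))}.
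\]
The rank one group generated by $U_{\pm\beta}$ commutes with $y(t)$. Its Cartan decomposition gives a compact subset $B$ of that group such that, for $X\in\g_\beta$, we have $\exp X\in B\beta^\vee(x)B$ with $|x|\asymp\max(1,\|X\|)$. So up to a bounded error, $\mu(y(t)\exp X)$ is the dominant conjugate of
\[
(\log|t|)\,y+(\log^+\|X\|)\,\beta^\vee .
\]
A dominant linear form attains its maximum on a Weyl orbit at the dominant element. Put $c=\frac12\min(1,\langle\lambda,\beta^\vee\rangle)$, which is positive because $\lambda$ is regular. We obtain
\[
\langle\pi(y(t)\exp X)v,v'\rangle\ll|t|^{-\theta\lambda(y)}\|X\|^{-c}.
\]
Since $c<1$, the function $|\chi(X)|\,\|X\|^{-c}$ is integrable, and hence
\begin{equation}\label{eq-low}
\langle\pi(y(t))E_Tv,v'\rangle\ll|t|^{-\theta\lambda(y)}|T|^{-c}.
\end{equation}
Choose $\eta>0$ with $C\eta<w_\beta(y)-\lambda(y)$, and take $|T|\asymp|t|^\eta$. Add \eqref{eq-low} to the bound of Proposition~\ref{prop-high}. The numbers $c$, $C$ and $\eta$ do not depend on $v$, $v'$, $\theta$ or $\epsilon$. Letting $\theta\to1$ and $\epsilon\to0$, we get
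\[
d_\pi(y)\ge\min\big(w_\beta(y)-C\eta,\ \lambda(y)+c\eta\big)>\lambda(y).\qedhere
\]
\end{proof}

\section{The special edge: subgroups of rank one}\label{s-edge}

In this section $\pi$ is a unitary representation of $G$ without invariant vectors. Let $S$ be a semisimple subgroup of rank one whose split torus is the image of a cocharacter $y$ of $A$, and order its roots so that $\rho_S(y)>0$. We say that $S$ has \emph{rate $d$ along $y$} if $\pi|_S$ is $\nu$-bounded with $(\rho_S-\nu)(y)=d$. By Lemma~\ref{lem-product}, the rates of commuting subgroups add.

\subsection{Two restriction lemmas}

\begin{lemma}\label{lem-rankone}
If $S$ centralizes $U_{\pm\beta}$ for a long root $\beta$, then $S$ has rate $\min(\omega_\beta(y),\rho_S(y))$ along $y$. If $G$ is odd and $S$ is one of the groups $L_j$, then $\pi|_S$ is tempered.
\end{lemma}

\begin{proof}
In $\Omega_\xi\otimes\sigma_\xi$, take the vectors $f\otimes u$ with $f$ a Schwartz function. By \eqref{eq-weil} their coefficients are $O(|t|^{-\omega_\beta(y)})$ on the double coset of $y(t)$ under a maximal compact subgroup of $S$. If $S=L_j$, then $\omega_\beta(\gamma_j^\vee)\ge\frac12$, and for smooth $u$ we gain a further factor $|t|^{-1/2+\epsilon}$ along $\gamma_j^\vee$ from \eqref{eq-genuine}. Apply Lemma~\ref{lem-chh} and integrate over $\xi$.
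\end{proof}

\begin{lemma}\label{lem-short}
In case (C), suppose that $\kappa>c$. Let $S$ be the group generated by $U_{\pm(e_1-e_2)}$. Then $\pi|_S$ is tempered, so $S$ has rate $a$ along $y=(1,-1,0,\dots,0)$.
\end{lemma}

\begin{proof}
The group $G$ is quaternionic skew-hermitian with $n\ge5$, or $E_{6(-14)}$, or $E_{7(-25)}$. Let $R$ be the unipotent radical of the parabolic subgroup defined by $y_2=(e_1+e_2)^\vee$. It is nilpotent of step at most two, and its center has Lie algebra
\[
\mathfrak z=\g_{2e_1}\oplus\g_{e_1+e_2}\oplus\g_{2e_2}.
\]
This is a quadratic space of dimension $a+2$ and Witt index one, and $S$ acts on it as its spin group. By Mackey's theory, $\pi|_S$ is a direct integral of representations $\operatorname{Ind}_{S_\xi}^S\tau$. Here $0\ne\xi\in\mathfrak z^*$, and $\tau$ is a unitary representation of $S_\xi R$ on which $\mathfrak z$ acts through $\xi$.

If $\xi$ is isotropic, or if its orthogonal complement is anisotropic, then $S_\xi$ is amenable and the induced representation is tempered. Otherwise we may assume that $\xi\in\g_{e_1+e_2}^*$. Then $S_\xi$ is reductive of rank one and contains $y(t)$. As in Section~\ref{ss-weil}, $\xi$ defines a nondegenerate form on $\operatorname{Lie}(R)/\mathfrak z$. This space has dimension $4a(r-2)+2b$, and $y$ acts on it with weights $\pm1$. By \eqref{eq-weil}, $\tau$ has a total set of vectors $u$ whose coefficients on $S_\xi$ decay with exponent $a(r-2)+b/2$ along $y$.

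Trivialize the induced representation by a locally bounded section $s$ of $S\to S/S_\xi$. Consider $f\otimes u$, where $f$ is bounded and supported in a compact set $B$, and let $g$ have Cartan projection $(\log|t|)y$. For $x\in B\cap gB$, the cocycle $s(x)^{-1}gs(g^{-1}x)$ has the same Cartan projection up to a bounded error. Moreover $B\cap gB$ has volume $O(|t|^{-2})$. Indeed $y(t)$ scales an isotropic coordinate on $\mathfrak z^*$ by $t^2$, and this coordinate is a submersion on the quadric in which $S/S_\xi$ is open. So the coefficient of $f\otimes u$ decays with exponent
\[
a(r-2)+b/2+2 .
\]
In our three cases this equals $2n-6$, $6$ and $10$, which is at least $a=\rho_S(y)$. Lemma~\ref{lem-chh} shows that the induced representation is tempered.
\end{proof}

\subsection{The estimate}

\begin{proposition}\label{prop-special}
If $\pi$ is irreducible and $y_i$ is special, then $d_\pi(y_i)\ge\lambda_G(y_i)$.
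\end{proposition}

\begin{proof}
In case (B) with $r=2$ we have $2y_1=(e_1+e_2)^\vee+(e_1-e_2)^\vee$. The two copies of $\SL_2$ commute. Each has rate $1$ by Lemma~\ref{lem-rankone}, as $(n-4)/2\ge1$. Hence $d_\pi(y_1)\ge1$.

In case (C) with $\kappa\le c$, the $r$ groups generated by $U_{\pm2e_i}$ commute. Each has rate $\kappa$ along $(2e_i)^\vee$, by Lemma~\ref{lem-rankone} with $\beta=2e_j$ for some $j\ne i$. Hence $d_\pi(y_r)\ge r\kappa$.

In case (C) with $\kappa>c$, we use the conjugate $(1,-1,1,-1,\dots)$ of $y_r$. The groups attached to $e_1-e_2,\ e_3-e_4,\dots$ commute, and each has rate $a=2\kappa$ by Lemma~\ref{lem-short}. If $r$ is odd we add the group attached to the roots proportional to $e_r$. It commutes with the others and has rate $\min(\kappa,b/2+c)$ by Lemma~\ref{lem-rankone}. In either case the sum of the rates is at least $\lambda_G(y_r)$.

In case (G), let $\beta$ be the long simple root, so that $\beta(y_1)=0$ and $2y_2=y_1+\beta^\vee$. The group of the dominant short root centralizes $U_{\pm\beta}$, and its half sum of roots takes the value $m$ on $y_1$. So it has rate $(m+3)/2$. The group $\SL_2$ of $\beta$ lies in a subgroup $\SL_2\ltimes k^2$ of the group $\SL_3$ generated by the long roots. Nontrivial characters of $k^2$ have unipotent stabilizers, so $\pi$ is tempered on this $\SL_2$. Hence $2d_\pi(y_2)\ge(m+3)/2+1$.
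\end{proof}

\section{The upper bound}\label{s-upper}

We now prove the first part of Theorem~\ref{main-pointwise}, in a more precise form.

\begin{theorem}\label{thm-upper}
Every unitary representation $\pi$ of $G$ without invariant vectors is $\nu_G$-bounded. In particular its smooth matrix coefficients are $O(\varphi_{\nu_G})$. If $v,v'$ lie in the isotypic components of the $K$-types $\tau,\tau'$, then
\[
|\langle\pi(g)v,v'\rangle|\le(\dim\tau\,\dim\tau')^2\,\|v\|\,\|v'\|\,\varphi_{\nu_G}(g).
\]
\end{theorem}

\begin{proof}
First let $\pi$ be irreducible. For small $\epsilon>0$, the form $\lambda=(1-\epsilon)\lambda_G+\epsilon^2\rho$ is regular and dominant, and $\lambda(y_i)<\lambda_G(y_i)$ for all $i$. Put
\[
\theta=\min_i d_\pi(y_i)/\lambda(y_i).
\]
Then $\theta>0$ by Theorem~\ref{thm-asymp}(1). Suppose that $\theta\le1$, and let $y_j$ attain the minimum. By Proposition~\ref{prop-special}, $y_j$ is not special. Lemma~\ref{lem-roots} then gives a long root $\beta$ with $\beta(y_j)=0$ and $w_\beta(y_j)>\theta\lambda(y_j)$. We may take $\beta$ positive. Proposition~\ref{prop-max}, applied to $\theta\lambda$, gives $d_\pi(y_j)>\theta\lambda(y_j)$, which is a contradiction.

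So $\theta>1$, and the $K$-finite coefficients of $\pi$ are $O(e^{-\lambda(\mu(g))})$ by Theorem~\ref{thm-asymp}(2). As $\epsilon$ is arbitrary, $\pi$ is $\nu_G$-bounded by \eqref{eq-sph} and Lemma~\ref{lem-chh}. A general $\pi$ is a direct integral of nontrivial irreducible representations, so it is $\nu_G$-bounded as well.

The assertion on smooth vectors is Lemma~\ref{lem-product} with the single group $G$. For the last assertion apply \eqref{eq-sandwich} to the isotypic projectors. The projector for $\tau$ is a measure dominated by $(\dim\tau)^2$ times the Haar probability measure of $K$.
\end{proof}

\section{The lower bound}\label{s-lower}

\subsection{Slowly decaying representations}

We need the following existence theorem for minimal representations.

\begin{theorem}\label{thm-minimal}
Suppose that one of the following holds.
\begin{itemize}
\item[(1)] $G$ is quasi-split in case (B) with $n$ even, or $G$ is in case (E), in case (F) with $m\ge2$, or in case (G).
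\item[(2)] $k=\C$, and $G$ is in case (B) or (F).
\end{itemize}
Then $G$ has a nontrivial irreducible unitary representation $\Pi$ for which the $k$-points of the identity component of $J$ act in \eqref{eq-svn} by the Weil representation alone. That is, the metaplectic cover splits over this group and the $\sigma_\xi$ are trivial on it.
\end{theorem}

The construction for groups of rank at least three is in \cite{Tor97}, following \cite{KS90,GW94}. For case (G) see \cite{Kaz90,Rum97,GS05}. For complex groups see also \cite{AB02}. For $\Spin_n(\C)$ the representation is the theta lift of the trivial representation of $\SL_2(\C)$, which is unitary by \cite{Li89}.

\begin{lemma}\label{lem-slow}
Let $\Pi$ be as in Theorem~\ref{thm-minimal}, and let $y$ be a nonzero cocharacter orthogonal to a long root $\beta$. There are smooth vectors $v,v'$ such that $\langle\Pi(y(t))v,v'\rangle$ is not $o(|t|^{-\omega_\beta(y)})$.
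\end{lemma}

\begin{proof}
Convolving a smooth vector with a suitable Schwartz function on $U_\beta$, we find a smooth $v\ne0$ whose $U_\beta$-spectrum is a compact set not containing $0$. In the Schr\"odinger model, $v$ is then a Schwartz function on $X^-$ with values in a Hilbert space that includes the variable $\xi$. Since its Fourier transform is not zero, we may translate $v$ by an element of $X^+$ so that $\int v(x)\,dx\ne0$. Convolving $v$ with a large cutoff function on $X^-$, we get a smooth $v'$ with $\langle\int v,v'(0)\rangle\ne0$.

The scalar omitted in \eqref{eq-weil} is a character of $t$ with values in the eighth roots of unity. As $|t|\to\infty$ through eighth powers, \eqref{eq-weil} and dominated convergence give
\[
|t|^{\omega_\beta(y)}\langle\Pi(y(t))v,v'\rangle\longrightarrow\Big\langle\int v(x)\,dx,\ v'(0)\Big\rangle\ne0.\qedhere
\]
\end{proof}

\subsection{Optimality}

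We restate the second part of Theorem~\ref{main-pointwise}, including what we know in the two excluded cases.

\begin{theorem}\label{thm-lower}
Let $\nu$ be dominant. Suppose that the smooth matrix coefficients of all unitary representations of $G$ without invariant vectors are $O(\varphi_\nu)$. Then $\nu(y_i)\ge\nu_G(y_i)$ for all $i$, except possibly for $i=2,3$ in case (F) with $m=4,8$.
\end{theorem}

\begin{proof}
By \eqref{eq-sph}, the inequality holds at $y_i$ as soon as some smooth coefficient is not $o(|t|^{-\lambda_G(y_i)})$ along $y_i$. We use the values of $\omega_\beta$ from Appendix~\ref{appendix}. None of the representations below has invariant vectors, because their coefficients tend to zero.

\emph{Case (A).} Take the unitary induction of the trivial character from a parabolic subgroup with Levi root system $A_{n-2}$. The half sum of positive roots of the Levi subgroup is conjugate to $\nu_G$. So $\varphi_{\nu_G}$ is itself a coefficient of this representation.

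\emph{Case (B).} On $L^2(V)$, the coefficient of a nonnegative Schwartz function that is positive at $0$ is $\asymp|t|^{-j}$ along $y_j$. This settles the edges with $j\le M$. If an edge with $j>M$ exists, then $G$ is quasi-split. If $G$ is not odd, apply Lemma~\ref{lem-slow} with $\beta=e_1-e_2$, for which $\omega_\beta(y_j)=M$. If $G$ is odd, then it is split. Apply the lemma to the split group $\Spin_{n+1}\supset G$, where $\omega_\beta(y_j)=(n-3)/2=M$.

\emph{Case (C).} For $\Sp_{2r}(k)$ with $k\ne\C$, use $L^2(k^{2r})$. For the other classical groups, $V$ carries a $G$-invariant symplectic form over $k$, and the metaplectic cover of $\Sp_k(V)$ splits over $G$ \cite{Kud94}. Use its Weil representation. For $E_{6(-14)}$ and $E_{7(-25)}$, use the scalar highest weight representation at the first Wallach point $a/2$ \cite{Wal79}. As $a/2$ is an integer, it is a representation of $G$. The coefficient of its highest weight vector at $(s_1,\dots,s_r)\in\fa$ is $\prod_i(\cosh s_i)^{-a/2}$.

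In each case we get a coefficient of size $\asymp|t|^{-j\kappa}$ along $y_j$. This settles all edges except $y_r$ when $\kappa>b/2+c$. There, dominance gives
\[
\nu(y_r)\ge\nu(y_{r-1})\ge\nu_G(y_{r-1})=\nu_G(y_r).
\]

\emph{Cases (E) and (F).} If $G$ is not odd, each edge under consideration is orthogonal to a long root with $\omega_\beta(y_i)=\lambda_G(y_i)$, and Lemma~\ref{lem-slow} applies. If $G$ is odd, embed it in split $E_6$. The long roots of $F_4$ occur once in the Lie algebra of $E_6$, and the short roots occur twice. So for $E_6$ the numbers $\omega_\beta(y_i)$ are those for $m=2$, which are the $\lambda_G(y_i)$. Apply Lemma~\ref{lem-slow} to $E_6$.

\emph{Case (G).} Lemma~\ref{lem-slow} settles $y_1$. Since $2y_2-y_1$ is a simple coroot,
\[
\nu(y_2)\ge\tfrac12\nu(y_1)\ge\tfrac12\nu_G(y_1)=\nu_G(y_2).\qedhere
\]
\end{proof}

Together with Lemma~\ref{lem-roots}(2), the next statement is Theorem~\ref{main-p}.

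\begin{theorem}\label{thm-p}
We have $p(G)=\max_i2\rho(y_i)/\lambda_G(y_i)$.
\end{theorem}

\begin{proof}
In Cartan coordinates, Haar measure has density $O(e^{2\rho})$. By \eqref{eq-sph}, $\varphi_{\nu_G}$ lies in $L^p(G)$ when $p$ exceeds the maximum. So Theorem~\ref{thm-upper} gives one inequality.

Conversely, let $p>p(G)$ and put $\nu=(1-2/p)\rho$. By Theorem~\ref{thm-asymp} and Lemma~\ref{lem-chh}, every nontrivial irreducible unitary representation is $\nu$-bounded. The same then holds for every unitary representation without invariant vectors, so $\nu$ satisfies the hypothesis of Theorem~\ref{thm-lower}. This gives $p\ge2\rho(y_i)/\lambda_G(y_i)$ for each edge covered by that theorem. In case (F) the maximum is attained at $y_1$ or $y_4$, so these edges suffice.
\end{proof}

\appendix
\section{Computations with roots}\label{appendix}

We prove Lemma~\ref{lem-roots} case by case.

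\subsection{The classical root systems}

In case (A) we have $2\rho(y_j)=mj(n-j)$. A root orthogonal to $y_j$ gives $\omega_\beta(y_j)=mj/2$ or $m(n-j)/2$. The largest ratio $2\rho/\lambda_G$ is $2n-2$, at $y_1$.

In case (B) we have $2\rho(y_j)=j(n-j-1)$. As a representation of $J$, the space $\g_1$ is $k^2\otimes k^{n-4}$. For $j\ge2$ take $\beta=e_1-e_2$. Then $y_j$ has weights $\pm1$ on $k^2$ and weights in $\{0,\pm1\}$ on $k^{n-4}$. Hence $\omega_\beta(y_j)=(n-4)/2$ and $w_\beta(y_j)=M$. For $j=1$ and $r\ge3$, the root $\beta=e_2-e_3$ gives $\omega_\beta(y_1)=1$. The ratio is $n-j-1$ for $j\le M$. For $j>M$ it is at most $\lfloor(n-1)^2/4\rfloor/M$. This is at most $n-2$ unless $n=7$ and $k=\C$, in which case the ratio at $y_3$ is $6$.

In case (C) we have $2\rho(y_j)=j\,(a(2r-j-1)+b+2c)$. For $j<r$, the root $\beta=2e_r$ gives $\omega_\beta(y_j)=ja/2$ and $w_\beta(y_j)=j\kappa$. The numbers $2\rho(y_j)/j\kappa$ decrease with $j$, and the first is $(2a(r-1)+b+2c)/\kappa$. We have $\lambda_G(y_r)<r\kappa$ only in the skew-hermitian case with $n=2r$ and for $E_{7(-25)}$. The ratio at $y_r$ is then $2r$ and $6$ respectively, which is less than the ratio at $y_1$.

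\subsection{The root systems of type $E$}

We use Bourbaki's numbering and the fundamental coweights $y_i$. Take $\beta=\alpha_4$ for $i\ne4$, and $\beta=\alpha_5$ for $i=4$. Let $N_l$ be the number of roots $\alpha$ with $\alpha(y_i)=l$ and $\langle\alpha,\beta^\vee\rangle=1$. Then $\omega_\beta(y_i)=\frac12\sum_{l>0}lN_l$. The table lists $(N_1,N_2,\dots)$, $\omega_\beta(y_i)$ and $2\rho(y_i)$.
\[
\begin{array}{c|lrr|lrr|lrr}
i&E_6&\omega&2\rho&E_7&\omega&2\rho&E_8&\omega&2\rho\\ \hline
1&(4)&2&16&(8)&4&34&(16,2)&10&92\\
2&(6)&3&22&(10,1)&6&49&(15,6,1)&15&136\\
3&(6,1)&4&30&(8,4)&8&66&(10,10,2,1)&20&182\\
4&(6,3)&6&42&(6,6,2)&12&96&(6,9,6,3,0,1)&30&270\\
5&(6,1)&4&30&(9,3,1)&9&75&(12,6,4,3)&24&220\\
6&(4)&2&16&(8,2)&6&52&(12,6,4)&18&168\\
7&&&&(6)&3&27&(12,6)&12&114\\
8&&&&&&&(12)&6&58
\end{array}
\]
The columns $\omega$ are the coefficients of the fundamental weight $\varpi_4=\lambda_G$ in the simple roots. The largest ratios are $8$, $9$ and $29/3$.

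\subsection{The root systems $F_4$ and $G_2$}

In case (F), take the long roots to be $\pm2x_i$ and $\pm x_0\pm x_1\pm x_2\pm x_3$, and the short roots to be $\pm x_i\pm x_j$. Let $\beta=2x_0$. For $y=(0,s_1,s_2,s_3)$ with $s_1\ge s_2\ge s_3\ge0$, put $s=s_1+s_2+s_3$. Then
\[
\omega_\beta(y)=\max(2s_1,s)+ms/2 .
\]
If $G$ is odd, then $w_\beta(y)=\omega_\beta(y)+s/2$, which is the same expression with $m=2$. The fundamental coweights are conjugate to
\[
(0,1,0,0),\quad(0,1,1,1),\quad(0,2,1,1),\quad(0,1,1,0).
\]
So the values of $\omega_\beta$ and of $2\rho$ on the four edges are
\[
\big(2+\tfrac m2,\ 3+\tfrac{3m}2,\ 4+2m,\ 2+m\big),\qquad(10+6m,\ 18+12m,\ 24+18m,\ 12+10m).
\]
Thus $w_\beta\ge\lambda_G$ on every edge. Equality holds on all edges if $m\le2$, and on $y_1$ and $y_4$ for every $m$. The largest ratio is attained at $y_4$ if $m\le4$, and at $y_1$ if $m=8$. It is $22/3$ for $k=\C$. For $k\neq\C$ it is $11/2$, $8$, $26/3$, $29/3$ when $m=1,2,4,8$.

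In case (G) we have $2\rho(y_1)=4m+6$ and $2\rho(y_2)=2m+4$. For the long simple root $\beta$, the weights of $y_1$ on $\g_1$ are $\pm3$ with multiplicity $1$ and $\pm1$ with multiplicity $m$. Hence $\omega_\beta(y_1)=(m+3)/2$. The largest ratio is attained at $y_1$, and it is $6$ for $m=3$ and $7$ for $m=9$. This proves Lemma~\ref{lem-roots}.

\begin{thebibliography}{CHH88}

\bibitem[AB02]{AB02} A. Astashkevich and R. Brylinski, \emph{Non-local equivariant star product on the minimal nilpotent orbit}, Adv. Math. 171 (2002).

\bibitem[Cas95]{Cas95} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.

\bibitem[CM82]{CM82} W. Casselman and D. Mili\v ci\'c, \emph{Asymptotic behavior of matrix coefficients of admissible representations}, Duke Math. J. 49 (1982).

\bibitem[Cow79]{Cow79} M. Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, in Lecture Notes in Math. 739, Springer, 1979.

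\bibitem[Cow23]{Cow23} M. Cowling, \emph{Decay estimates for matrix coefficients of unitary representations of semisimple Lie groups}, J. Funct. Anal. 285 (2023).

\bibitem[CHH88]{CHH88} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).

\bibitem[Duf79]{Duf79} M. Duflo, \emph{Repr\'esentations unitaires irr\'eductibles des groupes simples complexes de rang deux}, Bull. Soc. Math. France 107 (1979).

\bibitem[GS05]{GS05} W. T. Gan and G. Savin, \emph{On minimal representations definitions and properties}, Represent. Theory 9 (2005).

\bibitem[Gel76]{Gel76} S. Gelbart, \emph{Weil's representation and the spectrum of the metaplectic group}, Lecture Notes in Math. 530, Springer, 1976.

\bibitem[GW94]{GW94} B. Gross and N. Wallach, \emph{A distinguished family of unitary representations for the exceptional groups of real rank $=4$}, in Lie theory and geometry, Progr. Math. 123, 1994.

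\bibitem[How82]{How82} R. Howe, \emph{On a notion of rank for unitary representations of the classical groups}, in Harmonic analysis and group representations, Liguori, 1982.

\bibitem[HM79]{HM79} R. Howe and C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979).

\bibitem[Kaz90]{Kaz90} D. Kazhdan, \emph{The minimal representation of $D_4$}, in Progr. Math. 92, Birkh\"auser, 1990.

\bibitem[KS90]{KS90} D. Kazhdan and G. Savin, \emph{The smallest representation of simply laced groups}, in Israel Math. Conf. Proc. 2, 1990.

\bibitem[Kud94]{Kud94} S. Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. 87 (1994).

\bibitem[Li89]{Li89} J.-S. Li, \emph{Singular unitary representations of classical groups}, Invent. Math. 97 (1989).

\bibitem[Li95]{Li95} J.-S. Li, \emph{The minimal decay of matrix coefficients for classical groups}, in Harmonic analysis in China, Kluwer, 1995.

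\bibitem[LZ96]{LZ96} J.-S. Li and C.-B. Zhu, \emph{On the decay of matrix coefficients for exceptional groups}, Math. Ann. 305 (1996).

\bibitem[LS06]{LS06} H. Y. Loke and G. Savin, \emph{Rank and matrix coefficients for simply laced groups}, J. Reine Angew. Math. 599 (2006).

\bibitem[Mui97]{Mui97} G. Mui\'c, \emph{The unitary dual of $p$-adic $G_2$}, Duke Math. J. 90 (1997).

\bibitem[Oh02]{Oh02} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).

\bibitem[Rum97]{Rum97} K. Rumelhart, \emph{Minimal representations of exceptional $p$-adic groups}, Represent. Theory 1 (1997).

\bibitem[Tit66]{Tit66} J. Tits, \emph{Classification of algebraic semisimple groups}, in Proc. Sympos. Pure Math. 9, 1966.

\bibitem[Tor97]{Tor97} P. Torasso, \emph{M\'ethode des orbites de Kirillov--Duflo et repr\'esentations minimales des groupes simples sur un corps local de caract\'eristique nulle}, Duke Math. J. 90 (1997).

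\bibitem[Vog94]{Vog94} D. Vogan, \emph{The unitary dual of $G_2$}, Invent. Math. 116 (1994).

\bibitem[Wal79]{Wal79} N. Wallach, \emph{The analytic continuation of the discrete series I, II}, Trans. Amer. Math. Soc. 251 (1979).

\end{thebibliography}

\end{document}
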